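# The stochastic Stefan problem: white noise at the interface, and global existence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the one-dimensional two-phase Stefan problem driven by additive space-time white noise that does not vanish at the free boundary. The solution is unique path by path and is the Wong–Zakai limit of classical solutions, without renormalisation. Its interface is locally a fractional Brownian motion of index 3/4, and it blows up with positive probability. For noises that vanish at the interface and keep the phases separated, we prove that blow-up never occurs. Under linear growth conditions, the local solutions of Keller-Ressel–Müller and Hambly–Kalsi are therefore global.

## 1. Introduction

The two-phase Stefan problem with diffusivities $\eta_\pm>0$ and heat source $\xi$ is

$$
\begin{gathered}
\partial_tu=\eta_\pm\partial_x^2u+\xi\quad\text{for }\pm(x-s_t)>0,\qquad u(t,s_t)=0,\\
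\dot s_t=\eta_-\partial_xu(t,s_t-)-\eta_+\partial_xu(t,s_t+).
\end{gathered}\tag{1.1}
$$

Arbitrary heat capacities, conductivities and latent heat reduce to this form by scaling.

### Previous results

Kim, Zheng and Sowers [11] solved a one-phase problem with spatially smooth multiplicative noise, up to a stopping time. Keller-Ressel and Müller [9] constructed maximal local solutions of two-phase problems with spatially smooth noise vanishing at the interface. They obtained global solutions when the interface speed is a *bounded* function of the gradients, which excludes Stefan's law. In [10] they proved a Wong–Zakai theorem and the preservation of signs, both up to the explosion time.

For space-time white noise, Zheng [15] required the amplitude to vanish faster than $|x-s_t|^{3/2}$. Hambly and Kalsi [8] relaxed this to linear decay and allowed reflection, again up to a blow-up time. Their simulations indicate that this decay is close to necessary for the gradients in (1.1) to exist.

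The enthalpy formulation has global weak solutions for coloured noise [3, 5], but it does not provide a sharp interface. A supercooled problem with transport noise is studied in [12].

The sharp-interface theory of (1.1) thus has two restrictions: the noise must vanish at the interface, and solutions are only local. Theorem 1 removes the first for additive white noise. Theorem 2 removes the second for solutions with separated phases.

### White noise at the interface

Put $\eta(y)=\eta_\pm$ for $\pm y>0$. A **solution on $[0,T]$** is a pair of continuous functions $(u,s)$ with $s_0=0$, $u(0,\cdot)=u_0$ and $|u|\le C(1+|x|)$, such that

$$
\partial_t\big(u+\mathbf 1_{\{x>s_t\}}\big)=\partial_x^2\big(\eta(x-s_t)u\big)+\xi,\qquad u(t,s_t)=0. \tag{1.2}
$$

The first equation holds in distributions. For piecewise smooth functions, (1.2) is equivalent to (1.1). No sign condition or adaptedness is imposed.

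Let $\xi$ be space-time white noise. Let $u_0$ be bounded and uniformly Hölder of every order below $1/2$, with $u_0(0)=0$. An **approximation scheme** consists of:

- functions $u_0^n\in C_b^2$ with $u_0^n(0)=0$, converging to $u_0$ in these Hölder norms;
- random functions $\xi_n$, bounded and Lipschitz in $x$ uniformly on bounded time intervals, with $\xi_n(\varphi)=\xi(A_n\varphi)$. Here the $A_n$ are bounded operators on $L^2(\mathbb R_+\times\mathbb R)$ converging strongly to the identity.

One example is mollification with a spatial cutoff. Another is the Galerkin and piecewise linear scheme of [10], in a basis of bounded Lipschitz functions.

**Theorem 1.**

**(a) Well-posedness.** There are a stopping time $\tau>0$ and an adapted solution $(u,s)$ on $[0,\tau)$. Outside a single null set, every solution on any interval $[0,T]$ has $T<\tau$ and coincides with $(u,s)$. The interface is locally $C^\beta$ for every $\beta<3/4$. If $\tau<\infty$, then

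$$\limsup_{r<t,\ r,t\uparrow\tau}\frac{|s_t-s_r|}{\sqrt{t-r}}\ge c(\eta_+,\eta_-)>0.$$

**(b) Wong–Zakai theorem.** For any approximation scheme, let $(u^n,s^n)$ be the classical solutions of (1.1), with lifetimes $\tau_n$. Then $\mathbb P(\tau_n\le T<\tau)\to0$ for every $T$. In probability on $\{\tau>T\}$, $u^n\to u$ locally uniformly on $[0,T]\times\mathbb R$, and $s^n\to s$ in $C^\beta[0,T]$ for every $\beta<3/4$.

**(c) Local law.** Let $t>0$ with $\mathbb P(\tau>t)>0$. Conditionally on $\tau>t$, as $h\downarrow0$,

$$\Big(\frac{s_{t+ah}-s_t}{h^{3/4}}\Big)_{a\ge0}\Longrightarrow\Big(\frac{4(\sqrt{\eta_+}+\sqrt{\eta_-})}{3\sqrt\pi}\Big)^{1/2}\big(B^{3/4}_a\big)_{a\ge0}$$

in finite-dimensional distributions, where $B^{3/4}$ is standard fractional Brownian motion of index $3/4$. Almost surely, $s$ is non-differentiable at almost every $t<\tau$, and there is no interval on which it is $C^\beta$ with $\beta>3/4$.

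**(d) Blow-up.** $\mathbb P(\tau\le T)>0$ for every $T>0$.

### Global existence

Here we use the frame of the interface, $v_\pm(t,y)=\pm u(t,s_t\pm y)$. Let $I=(0,1)$ or $(0,\infty)$, and put $\|v\|_*=\sup_y|v(y)|/y$.

Let $\tau>0$ be a stopping time and let $s$ be adapted and $C^1$ on $[0,\tau)$. Let $v_\pm\ge0$ be adapted, with deterministic initial values, and continuous on $[0,\tau)$ in the norm $\|\cdot\|_*+\|\cdot\|_2+\|\cdot\|_\infty$. Each $v_\pm(t,\cdot)$ is continuous, vanishes on $\partial I$, and has a derivative $a_\pm(t)$ at $0$. Assume that, in distributions on $I$,

$$
dv_\pm=\big(\eta_\pm\partial_y^2v_\pm\pm\dot s\,\partial_yv_\pm+f_\pm\big)dt+\sum_kg_\pm^k\,dW^k+\nu_\pm. \tag{1.3}
$$

The $W^k$ are independent Brownian motions, and $f_\pm,g^k_\pm$ are predictable. The reflection measures $\nu_\pm\ge0$ are carried by $\{v_\pm=0\}$, and are zero if $I=(0,\infty)$.

For some $K\geq1$ and some $b\in L^2(I)$ with $0\le b\le1$, put $\gamma_\pm=K(\min(b,y)+v_\pm)$. Assume, for all test functions $\varphi$,

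$$
|f_\pm|\le K(b+v_\pm),\qquad \sum_k\langle g^k_\pm,\varphi\rangle^2\le\|\gamma_\pm\varphi\|_1^2+\|\gamma_\pm\varphi\|_2^2, \tag{G}
$$

$$
-K(1+a_+)\le\dot s\le K(1+a_-). \tag{S}
$$

Condition (G) covers white noise and noise with bounded covariance. Condition (S) covers Stefan's law, and every Lipschitz law that is nonincreasing in $a_+$ and nondecreasing in $a_-$. The signs in (S) matter: the reversed Stefan law can blow up even without noise [14].

**Theorem 2.** Under (G) and (S), almost surely, for every $T<\infty$,

$$\sup_{t<\tau\wedge T}\big(\|v_\pm(t)\|_\infty+\|v_\pm(t)\|_*+|\dot s_t|\big)<\infty .$$

**Corollary 3.** Suppose the interface law satisfies (S), and the initial data are deterministic with separated phases.

(i) The maximal solution of the reflected white-noise problem of [8] is global if its drift and volatility satisfy $|f_i|\le K(1+v(y))$ and $|\sigma_i|\le K(y+v(y))$.

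(ii) In the Dirichlet case of the forward-invariance theorem of [10], the solution is global if the drifts do not depend on $\partial_xv$, $|\mu_\pm(y,v)|\le K(b(|y|)+|v|)$ and $|\sigma_\pm(y,v)|\le K|v|$.

For the deterministic counterpart, see [4]. We do not treat multiplicative noise that is nonzero at the interface, or continuation after blow-up.

### Method

Additive noise creates supercooled regions arbitrarily close to the interface, so the monotonicity used in the enthalpy theory is lost. We show that a strict comparison principle for *interfaces* survives (Proposition 3.3). The proof uses duality, in the tradition of Oleinik [13], with test functions that remain concave near the interface.

Comparison implies that uniqueness fails for at most countably many shifts of the noise in a suitable Cameron–Martin direction. It therefore fails with probability zero. This last device is familiar from random-field models; compare [1].

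Theorem 2 is proved by rescaling at a large gradient. The norm $\|\cdot\|_*$ and the form of the associated kernel bounds come from [8].

## 2. Pathwise estimates

Fix $\kappa\in[0.48,1/2)$ and put $\alpha=(1+\kappa)/2$. Constants may depend on $\eta_\pm$ and $\kappa$. Using Hölder norms for the metric $|t-t'|^{1/2}+|x-x'|$, set

$$\|Z\|_T=\sup_{k\in\mathbb Z}(1+|k|)^{-1}\|Z\|_{C^\kappa([0,T]\times[k-1,k+1])}.$$

A **datum** is a pair $Z=(Z^+,Z^-)$ with these norms finite, such that

$$(\partial_t-\eta_\pm\partial_x^2)Z^\pm=\xi,\qquad Z^\pm(0,\cdot)=u_0,\qquad u_0(0)=0,$$

for a common distribution $\xi$ and a common function $u_0$. In Sections 2 and 3 the datum is deterministic. For $F\in L^2$, let $\mathcal PF$ be the pair of heat potentials of $F$. By Cauchy–Schwarz it is a datum, with $u_0=0$ and $\xi=F$.

Equation (1.2) says that

$$
\Big[\int(u+\mathbf 1_{x>s})\varphi\,dx\Big]_q^t=\int_q^t\!\!\int\Big((u+\mathbf 1_{x>s})\varphi_r+\eta(x-s_r)u\,\varphi_{xx}\Big)dx\,dr+\xi_{q,t}(\varphi), \tag{2.1}
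$$

where

$$\xi_{q,t}(\varphi)=\Big[\int Z^+\varphi\,dx\Big]_q^t-\int_q^t\!\!\int Z^+(\varphi_r+\eta_+\varphi_{xx})\,dx\,dr .$$

The function $\eta(x-s_r)u$ is continuous. So, by mollification, (2.1) extends to Lipschitz $\varphi$ with Gaussian decay, together with their derivatives, for which $\varphi_{xx}$ is a bounded function plus a bounded multiple of a Dirac mass.

On $\{\pm(x-s_t)>0\}$, the function $w^\pm=u-Z^\pm$ solves the homogeneous heat equation with zero initial value. The maximum principle shows that $s$ determines $u$, and that

$$|w^\pm(t,x)|\le\sup_{r\le t}|Z^\pm(r,s_r)|. \tag{2.2}$$

**Lemma 2.1.** For $r<t$ let $D=\sup_{[r,t]}|s-s_r|$ and $\ell=\sqrt{t-r}+D$. Let $\omega=\sup|u|+\operatorname{osc}Z^+$, taken over $[r,t]\times[s_r-2\ell,s_r+2\ell]$. Then $D\le C_0\omega\ell$, with $C_0=C_0(\eta_\pm)$.

*Proof.* Take $\chi$ smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Use (2.1) on $[r,t']$, for $t'\le t$, with $\varphi=\chi((x-s_r)/\ell)$. The indicator contributes $s_r-s_{t'}$. Subtracting a constant from $Z^+$ does not change $\xi_{r,t'}(\varphi)$. So the other terms are bounded by $C\omega(\ell+(t-r)/\ell)\le 2C\omega\ell$. ∎

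By uniform continuity, $\omega\to0$ as $t-r\to0$. Hence every solution satisfies

$$|s_t-s_r|=o(\sqrt{t-r})\quad\text{uniformly on }[0,T]. \tag{2.3}$$

For $\rho\in(0,1]$, call $s$ **$(\varepsilon,\rho)$-flat** if $|s_t-s_r|\le\varepsilon\sqrt{t-r}$ whenever $0\le t-r\le\rho$.

**Lemma 2.2.** There is $\varepsilon_0=\varepsilon_0(\eta_\pm)>0$ with the following property. If $T\le A$, $\|Z\|_T\le A$ and $s$ is $(\varepsilon_0,\rho)$-flat on $[0,T]$, then

$$|u(t,x)|\le C\big(|x-s_t|^\kappa+|x-s_t|\big),\qquad|s_t-s_r|\le C|t-r|^\alpha, \tag{2.4}$$

with $C=C(A,\rho)$. In particular, every solution satisfies (2.4) for some $C$.

*Proof.* Flatness bounds $s$, and (2.2) then bounds $w^\pm$. Fix $t_0>0$ and put

$$R=\sqrt{(x-s_{t_0})^2+t_0-t},\qquad y=x-s_{t_0}+2\varepsilon_0R.$$

On the region $\{x\ge s_t,\ (t_0-\rho)^+\le t\le t_0\}$ we have $\varepsilon_0R\le y\le(1+2\varepsilon_0)R$. Also $y_t=-\varepsilon_0/R$, $|y_x-1|\le2\varepsilon_0$ and $y_{xx}\le2\varepsilon_0/R$. So, for small $\varepsilon_0$,

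$$(\partial_t-\eta_+\partial_x^2)y^\kappa\ge\kappa y^{\kappa-2}\Big[\tfrac{\eta_+}2(1-2\varepsilon_0)^2-\varepsilon_0(1+2\varepsilon_0)(1+2\eta_+)\Big]\ge0 .$$

Let $W=w^+-w^+(t_0,s_{t_0})$. Then $|W|\le CR^\kappa$ on the parabolic boundary of the region:

- on the curve, because $w^+=-Z^+$;
- at $t=t_0-\rho$, because $W$ is bounded;
- at $t=0$, because $|W|=|Z^+(t_0,s_{t_0})-Z^+(0,0)|\le Ct_0^{\kappa/2}$.

The maximum principle gives $|W|\le Cy^\kappa$ throughout the region. At $t=t_0$ this is the first estimate for $x>s_{t_0}$. The other side is symmetric.

For $t-r\le\rho$, Lemma 2.1 now applies with $\ell\le2\sqrt{t-r}$ and $\omega\le C(t-r)^{\kappa/2}$. This gives the second estimate. ∎

**Lemma 2.3.** There is $h=h(A,\rho)>0$ with the following property. Suppose $T\le A$, $\|Z\|_T\le A$ and $t_0\le T\le t_0+h$. If a solution on $[0,T]$ is $(\varepsilon_0/2,\rho)$-flat on $[0,t_0]$, then it is $(\varepsilon_0,\rho)$-flat on $[0,T]$.

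*Proof.* By (2.3), the function $m(t_1)=\sup_{t_0\le r<t\le t_1}|s_t-s_r|/\sqrt{t-r}$ is continuous and starts from $0$. While $m(t_1)\le\varepsilon_0/2$, the curve is $(\varepsilon_0,\rho)$-flat on $[0,t_1]$. Lemma 2.2 then gives $m(t_1)\le Ch^{\kappa/2}$, which is less than $\varepsilon_0/2$ for small $h$. ∎

**Lemma 2.4.** The set of triples $(Z,u,s)$ on $[0,T]$ for which $(u,s)$ is a solution, $\|Z\|_T\le A$ and $\|s\|_{C^\alpha}\le A$ is compact for locally uniform convergence.

*Proof.* Estimate (2.4) holds uniformly, so $u$ is uniformly small near the curve. Away from the curve, apply interior estimates to the bounded caloric functions $w^\pm$, extended by zero to $t<0$. Arzelà–Ascoli applies, and (2.1) passes to the limit. ∎

Call a datum **regular** if $u_0\in C_b^2$ and $\xi$ is a measurable function, bounded and Lipschitz in $x$ uniformly on bounded time intervals.

**Lemma 2.5.** A regular datum has a classical solution, with $s\in C^1$ and (1.1) satisfied, on a maximal interval $[0,\tau_{\rm cl})$. If $\tau_{\rm cl}<\infty$, then $s$ is not $(\varepsilon_0,\rho)$-flat on $[0,\tau_{\rm cl})$ for any $\rho$.

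*Proof.* In the moving frame, the system is

$$\partial_tv_\pm=\eta_\pm\partial_y^2v_\pm\pm\dot s\,\partial_yv_\pm\pm\xi(t,s_t\pm y),\qquad\dot s=\eta_-\partial_yv_-(t,0)-\eta_+\partial_yv_+(t,0).$$

Let $E=\{v\in BUC^1(\mathbb R_+):v(0)=0\}$. The nonlinearity is locally Lipschitz from $E^2\times\mathbb R$ to $(L^\infty)^2\times\mathbb R$. The Dirichlet semigroup maps $L^\infty$ to $E$ with norm $O(1+t^{-1/2})$. Picard iteration gives a maximal solution, and by the singular Gronwall lemma it continues while $\dot s$ is bounded. It is locally in $W^{1,2}_p$ for $t>0$, so integration by parts gives (1.2).

Suppose that $\tau_{\rm cl}<\infty$ and $s$ is flat. Then (2.4) holds uniformly. For $t<\tau_{\rm cl}$ put

$$N=1+\sup_{[0,t]}|\dot s|,\qquad \ell=\frac{\min(1,\eta_+,\eta_-)}{2N},\qquad\psi(y)=B\ell^\kappa\Big(\frac{2y}\ell-\frac{y^2}{\ell^2}\Big).$$

On $[0,\ell]$ we have $-\eta_\pm\psi''-N|\psi'|\ge B\eta_\pm$ and $\psi\ge By$. Also $\psi(\ell)=B\ell^\kappa$. So $|v_\pm|\le\psi$ on $[0,t]\times[0,\ell]$, for some $B$ independent of $t$. Differentiating at $y=0$ gives $N\le1+CN^{1-\kappa}$. Thus $\dot s$ is bounded, a contradiction. ∎

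## 3. A comparison principle without sign conditions

### 3.1 Expansion of the interface

Put $\Psi(\theta,y)=\operatorname{erfc}\big(|y|/\sqrt{4\eta(y)\theta}\big)$.

**Lemma 3.1.** Let $(u,s)$ be a solution on $[0,T]$. Let $0<H\le1$, $\delta=H^{3/5}$ and $0\le q\le t\le\min(q+H,T)$. Put $\psi^t(r,x)=\Psi(t+\delta^2-r,x-s_q)$. Then

$$s_t-s_q=-\int u(q,x)\psi^t(q,x)\,dx-\xi_{q,t}(\psi^t)+O(H^{0.85}).$$

The implied constant depends only on the constant in (2.4).

*Proof.* Write $\psi=\psi^t$, $x_0=s_q$ and $\theta=t+\delta^2-r$. Let $D=\sup_{[q,t]}|s-x_0|\le CH^\alpha$. Then

$$\psi_{xx}=-\frac{\psi_r}{\eta(x-x_0)}-\frac{c}{\sqrt\theta}\,\delta_{x_0},\qquad|\psi_r|\le C|x-x_0|\theta^{-3/2}.$$

In (2.1) we may replace $u+\mathbf 1_{x>s}$ by $e=u+\mathbf 1_{x>s}-\mathbf 1_{x>x_0}$. The coefficient of $\psi_r$ becomes $e-u\,\eta(x-s_r)/\eta(x-x_0)$. It vanishes unless $x$ lies between $x_0$ and $s_r$, where it is bounded. It therefore contributes $O(D^2/\delta)$.

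By (2.4), the Dirac mass contributes $O(D^\kappa\sqrt H)$. Finally $e(q,\cdot)=u(q,\cdot)$, and

$$\int e(t,x)\psi(t,x)\,dx=-(s_t-x_0)+O(D^2/\delta)+O(\delta^{1+\kappa}).$$

Since $\kappa\ge0.48$, each error is $O(H^{0.85})$. ∎

### 3.2 Concave test functions

We use Sturm's theorem [2, 7]. For a bounded solution of a uniformly parabolic linear equation on $\mathbb R$, whose coefficients are smooth with bounded derivatives, the number of sign changes does not increase in time.

Let $G(y)=e^{-y^2/4\eta(y)}$ and $y_0=\frac12\sqrt{\min(\eta_+,\eta_-)}$. Then $G\in C^{1,1}$, $G$ is strictly concave on $[-2y_0,2y_0]$, and $G''$ changes sign exactly twice.

**Lemma 3.2.** There are $\varepsilon,c,C>0$, depending only on $\eta_\pm$, with the following property. Let $a(\theta,x)$ be smooth on $[1,\theta_1]\times\mathbb R$, take values between $\eta_-$ and $\eta_+$, and equal $\eta(x)$ for $|x|\ge\varepsilon\sqrt\theta$. Let $\Gamma\geq0$ be the bounded solution of

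$$\Gamma_\theta=a\Gamma_{xx},\qquad\Gamma(1,\cdot)=G.$$

Then $\iint\Gamma_{xx}^2\le C$, and

$$\Gamma_{xx}\le0,\qquad\Gamma\ge c\,\theta^{-3/5}\qquad\text{for }|x|\le y_0\sqrt\theta.$$

*Proof.* The first claim follows from $\frac d{d\theta}\int\Gamma_x^2=-2\int a\Gamma_{xx}^2$.

Write $\Gamma=\theta^{-1/2}G(y)f(\sigma,y)$, with $y=x/\sqrt\theta$ and $\sigma=\log\theta$. Put $b=a/\eta$, so that $b\ge b_0(\eta_\pm)>0$. Then $f(0,\cdot)=1$ and

$$f_\sigma=-b\,Lf+g,\qquad Lf=-\frac\eta G(Gf_y)_y,\qquad g=\frac{1-b}{2G}(yGf)_y.$$

For $|x|>\varepsilon\sqrt{\theta_1}$, the difference $\Gamma-\theta^{-1/2}G(y)$ solves a constant-coefficient heat equation with zero data at $\theta=1$. So $f$ and its derivatives are bounded at infinity, which justifies the integrations by parts below.

The operator $L$ is symmetric in $L^2(\mu)$, where $\mu=G\,dy/\eta$. Let $m(\sigma)$ be the $\mu$-average of $f$, and put

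$$E=\int f_y^2\,G\,dy=\langle Lf,f-m\rangle_\mu,\qquad D=\|Lf\|_\mu.$$

Apply the Gaussian Poincaré inequality to the odd extension of $f-f(\sigma,0)$ from each half-line. This gives

$$\|f-m\|_\mu+\sup_{|y|\le1+2y_0}|f-m|\le C\sqrt E,\qquad\text{and hence}\qquad\sqrt E\le CD.$$

Since $1-b$ is supported in $|y|\le\varepsilon$, we have $\|g\|_\mu\le C\sqrt\varepsilon(|m|+D)$. Now $E'=2\langle Lf,f_\sigma\rangle_\mu$ and $\int Lf\,d\mu=0$. So, for small $\varepsilon$,

$$E'\le-b_0D^2+C\varepsilon m^2,\qquad|m'|\le C\sqrt\varepsilon\,(D+|m|).$$

Put $Q=E/m^2$ and $d=D/m$. Initially $m=1$ and $Q=0$. While $m>0$ and $Q\le1$, we have $Q\le Cd^2$ and $Qd\le Cd^2$. Therefore

$$Q'\le-\tfrac{b_0}2d^2+C\varepsilon\le-cQ+C\varepsilon.$$

It follows that $Q\le C\varepsilon$, that $\int_0^\sigma d^2\le C\varepsilon\sigma$, and that $|\log m|\le C\sqrt\varepsilon\,\sigma$. By continuity these bounds hold on the whole interval. For small $\varepsilon$ we conclude that

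$$m\ge\theta^{-1/10},\qquad \sup_{|y|\le2y_0}|f/m-1|\le C\sqrt\varepsilon .$$

This proves the lower bound on $\Gamma$.

It also shows that $Gf$, like $G$, has a negative second difference on each of $[-2y_0,-y_0]$ and $[y_0,2y_0]$. So $\Gamma_{xx}<0$ at some point of each interval. Suppose that $\Gamma_{xx}>0$ somewhere between these two points.

The function $\Gamma_{xx}$ solves $\partial_\theta\Gamma_{xx}=(a\Gamma_{xx})_{xx}$, so it changes sign at most twice by Sturm's theorem. Then $\Gamma(\theta,\cdot)$ is concave near $+\infty$. This is impossible for a positive function tending to zero. ∎

### 3.3 Strict ordering

Fix $0<\varepsilon_1<\min(\varepsilon,y_0,1)$ with $\varepsilon_1|\eta_+-\eta_-|\le\eta_+$. For $0<q'-q\le1$, call a solution **calm on $[q,q']$** if

$$|s_t-s_r|\le\varepsilon_1\sqrt{t-r}\quad\text{and}\quad|u(t,x)|\le\varepsilon_1$$

whenever $q\le r\le t\le q'$ and $|x-s_q|\le\sqrt{q'-q}$. Define

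$$F_{q,x_0}(t,x)=(t-q)^{-2/3}\,\mathbf 1\{0<t-q<1,\ |x-x_0|<\sqrt{t-q}\}.$$

This function belongs to $L^2$, since $\int_0^1t^{-5/6}dt<\infty$.

**Proposition 3.3.** Let $\lambda>0$ and $F=F_{q,x_0}$. Let $(u,s)$ and $(\tilde u,\tilde s)$ be solutions on $[0,q']$ for the data $Z+\lambda\mathcal PF$ and $Z$ respectively. Suppose they agree on $[0,q]$, that $s_q=x_0$, and that both are calm on $[q,q']$. Then $s<\tilde s$ on $(q,q']$.

*Proof.* **The curves separate.** Subtract the two expansions of Lemma 3.1, with $t=q+H$:

$$\tilde s_t-s_t=\lambda\int_q^t\!\!\int F\psi^t+O(H^{0.85}).$$

On the part of the support of $F$ where $r-q\le H/2$, we have $\psi^t\ge c$. So the integral is at least $cH^{5/6}$. Since $5/6<0.85$, we get $s<\tilde s$ just after $q$.

**They do not meet again.** Suppose $t>q$ is the first time at which $s_t=\tilde s_t$. For $q\le r\le t$ put

$$m=u-\tilde u+\mathbf 1_{s_r<x<\tilde s_r},\qquad a=\eta(x-s_r),\qquad e=\big(\eta_++(\eta_--\eta_+)\tilde u\big)\mathbf 1_{s_r<x<\tilde s_r}.$$

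Subtracting the two equations gives

$$\partial_rm=\partial_x^2(am-e)+\lambda F,\qquad m(q,\cdot)=0.$$

By calmness, $e\ge0$, and both curves lie in $\{|x-s_t|\le\varepsilon_1\sqrt{t-r}\}$.

Fix $\delta\in(0,1)$. By mollification, choose smooth $a_j\to a$ almost everywhere, with values between $\eta_-$ and $\eta_+$, that equal $\eta(x-s_t)$ for $|x-s_t|\ge\varepsilon_1\sqrt{t-r+\delta^2}$. Lemma 3.2 provides solutions

$$\varphi_j(r,x)=\delta^{-1}\Gamma_j\big(1+(t-r)/\delta^2,\ (x-s_t)/\delta\big)$$

of $\partial_r\varphi_j+a_j\partial_x^2\varphi_j=0$. On the set $\mathcal C=\{|x-s_t|\le y_0\sqrt{t-r}\}$ they satisfy $\partial_x^2\varphi_j\le0$ and $\varphi_j\ge c\delta^{1/5}$. Testing the equation for $m$ gives

$$\int m(t,x)\,\delta^{-1}G\Big(\frac{x-s_t}\delta\Big)dx=\iint\Big((a-a_j)m\,\partial_x^2\varphi_j-e\,\partial_x^2\varphi_j+\lambda F\varphi_j\Big).$$

Consider the three terms on the right.

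- The first tends to zero as $j\to\infty$, by the uniform $L^2$ bound on $\partial_x^2\varphi_j$.
- The second is nonnegative, because $e$ is supported in $\mathcal C$.
- The third is at least $c'\delta^{1/5}$, with $c'>0$ independent of $j$ and $\delta$, because $\mathcal C$ contains a neighbourhood of $(q,x_0)$.

On the left, $m(t,\cdot)=u(t,\cdot)-\tilde u(t,\cdot)$, so (2.4) bounds the integral by $C\delta^\kappa$. Thus $c'\delta^{1/5}\le C\delta^\kappa$ for all small $\delta$, which is false. ∎

## 4. Proof of Theorem 1(a) and (b)

Let $Z^\pm$ and $Z_n^\pm$ solve the heat equations on the line with data $(u_0,\xi)$ and $(u_0^n,\xi_n)$.

The operators $A_n$ are uniformly bounded. So the Gaussian parts of these fields have bounded variance on $[0,T]\times\mathbb R$, and their increments have variance at most $C(|t-t'|^{1/2}+|x-x'|)$, uniformly in $n$. They also converge pointwise in $L^2(\mathbb P)$.

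For $\kappa<\kappa'<1/2$, Kolmogorov's criterion bounds all moments of their $C^{\kappa'}$ norms, uniformly in $n$ and in the box $[0,T]\times[k-1,k+1]$. Hence the $C^\kappa$ norm of $Z_n-Z$ on each box tends to zero in $L^2(\mathbb P)$. Summing with weights $(1+|k|)^{-2}$ shows that $Z$ is almost surely a datum, and that

$$\|Z_n-Z\|_T\to0\quad\text{in probability, for every }T. \tag{4.1}$$

### Uniqueness

For rationals $0\le q<q'\le q+1$, let $U_q$ be the set of data with exactly one solution on $[0,q]$. Let $N_{q,q'}\subset U_q$ consist of those data having two solutions on $[0,q']$, calm on $[q,q']$, whose interfaces differ at time $q'$.

These sets are Borel for locally uniform convergence. Indeed, by Lemmas 2.2 and 2.4 the set of all solution triples on a given interval is σ-compact, and calmness is a closed condition. Each existence condition above therefore defines a projection of a σ-compact set. For the same reason $Z\mapsto s_q(Z)$ is Borel on $U_q$. Set $s_q(Z)=0$ off $U_q$.

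Put $Z^\lambda=Z+\lambda\mathcal PF_{q,s_q(Z)}$. This does not change $Z$ on $[0,q]$. Each $\lambda$ with $Z^\lambda\in N_{q,q'}$ gives a nonempty open interval, lying between two possible values of $s_{q'}$. By Proposition 3.3, intervals belonging to different $\lambda$ are disjoint. So there are at most countably many such $\lambda$.

By Fubini, $\mathbb P(Z^\lambda\in N_{q,q'})=0$ for some $\lambda$. Conditionally on the noise up to time $q$, the shift is a fixed $L^2$ function supported after $q$. By the Cameron–Martin theorem, $Z^\lambda$ and $Z$ have equivalent laws. Hence $\mathbb P(Z\in N_{q,q'})=0$.

Now suppose a datum has two distinct solutions on some $[0,T]$, and let $t_0$ be the infimum of such $T$. By continuity there is exactly one solution on $[0,q]$ for each $q\le t_0$.

By (2.3) and Lemmas 2.2 and 2.3, there is $h>0$ such that all solutions on intervals $[0,T]$ with $t_0\le T\le t_0+h$ satisfy (2.4) with one constant. They are therefore calm on all sufficiently short subintervals.

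There are rationals $q'>t_0$, arbitrarily close to $t_0$, at which two interfaces differ. Choose such a $q'$, and a rational $q\in[0,t_0]$ close to $t_0$. Then the datum belongs to $N_{q,q'}$.

Thus, almost surely, any two solutions agree on their common interval.

### Existence and convergence

Fix a datum $Z$ with this uniqueness property, and regular data $Z_n$ with $\|Z_n-Z\|_T\to0$ for all $T$. Call $T$ *good* if, for large $n$, we have $\tau_n>T$, the $s^n$ are bounded in $C^\alpha[0,T]$, and $(u^n,s^n)$ converges locally uniformly to a solution $(u,s)$ for $Z$. The time $0$ is good.

Suppose $T\le T_0$ is good and $s$ is $(\varepsilon_0/4,\rho)$-flat on $[0,T]$. By interpolation $s^n\to s$ in $C^{1/2}[0,T]$. So $s^n$ is $(\varepsilon_0/2,\rho)$-flat for large $n$.

Lemmas 2.3, 2.5 and 2.2 then give $h>0$, depending only on $Z$, $T_0$ and $\rho$, such that for large $n$ we have $\tau_n>T+h$ and the $s^n$ are bounded in $C^\alpha[0,T+h]$. By Lemma 2.4 and uniqueness, the whole sequence converges. So $T+h$ is good.

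Let $\tau>0$ be the supremum of the good times. If $\tau<\infty$, the preceding step shows that $s$ is not $(\varepsilon_0/4,\rho)$-flat on $[0,\tau)$ for any $\rho$. With (2.3), this gives the blow-up criterion in (a). It also shows that no solution exists on $[0,\tau]$.

Consequently $\tau>T$ exactly when a solution exists on $[0,T]$. This event, and the solution on it, are Borel functions of $Z|_{[0,T]}$, as above. So $\tau$ is a stopping time of the completed filtration of the noise, and the solution is adapted.

By (4.1), every subsequence of a scheme has a further subsequence to which this argument applies almost surely. Since $\kappa$ may be arbitrarily close to $1/2$, parts (a) and (b) follow. ∎

## 5. Proof of Theorem 1(c) and (d)

### The local law

Put $H=h^{9/10}$, $q=t-H/2$ and $\delta=H^{3/5}$. On $\{\tau>t\}$, apply Lemma 3.1 at the times $t+ah$ and $t$, and subtract. The error is $O(h^{0.765})$.

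We have $|\partial_\theta\Psi|\le C\theta^{-1}e^{-cy^2/\theta}$. So by (2.4) the two terms containing $u(q,\cdot)$ differ by $O(hH^{(\kappa-1)/2})=O(h^{0.766})$. Therefore

$$s_{t+ah}-s_t=-X_{h,a}+o(h^{3/4}),\qquad X_{h,a}=\xi_{q,t+ah}(\psi^{t+ah})-\xi_{q,t}(\psi^t).$$

Set $s_q=0$ on $\{\tau\le q\}$, so that $X_{h,a}$ is always defined. Given $\mathcal F_q$, it is a Wiener integral of the noise after time $q$. By translation invariance, the process $X_{h,\cdot}$ is independent of $\mathcal F_q$.

By scaling, $h^{-3/4}X_{h,\cdot}$ has the law of the Wiener integrals of

$$\mathbf 1_{r>-H/(2h)}\Big[\Psi(a+\delta^2/h-r,y)\mathbf 1_{r<a}-\Psi(\delta^2/h-r,y)\mathbf 1_{r<0}\Big].$$

Here $H/h\to\infty$ and $\delta^2/h\to0$. By dominated convergence, these kernels converge in $L^2(\mathbb R^2)$ to

$$K_a(r,y)=\Psi(a-r,y)\mathbf 1_{r<a}-\Psi(-r,y)\mathbf 1_{r<0}.$$

The limit process is centred Gaussian with stationary increments. The Laplace transform of $\Psi(\cdot,y)$ is $\lambda^{-1}e^{-|y|\sqrt{\lambda/\eta(y)}}$, so Plancherel's theorem gives

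$$\|K_a\|_2^2=\frac{\sqrt{\eta_+}+\sqrt{\eta_-}}{2\sqrt2\,\pi}\int_{\mathbb R}\frac{|e^{i\omega a}-1|^2}{|\omega|^{5/2}}\,d\omega=\frac{4(\sqrt{\eta_+}+\sqrt{\eta_-})}{3\sqrt\pi}\,a^{3/2}.$$

The event $\{\tau>t\}$ can be approximated in probability by events in $\mathcal F_{t'}$ with $t'<t$. These are independent of $X_{h,\cdot}$ for small $h$. So the convergence persists under the conditioning.

In particular, for $\beta>3/4$ we have $\limsup_{h\downarrow0}h^{-\beta}|s_{t+h}-s_t|=\infty$ almost surely on $\{\tau>t\}$. Fubini's theorem gives the last assertions of (c). ∎

### Blow-up

We show that strong supercooling contradicts the heat balance, as in the deterministic theory [14].

Put $Q=[0,1]\times[-1,1]$ and $\omega_0=1/(8C_0)$. The rescaling $(u(R^2t,Rx),\,s_{R^2t}/R)$ preserves (1.2) and multiplies the noise amplitude by $\sqrt R$. Taking $R$ small, we may assume that $u_0$ contributes at most $\omega_0/2$ to $|Z^\pm|$ on $Q$. It then suffices to prove $\mathbb P(\tau\le1)>0$.

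Choose a smooth $\phi$ with $0\le\phi\le1$, equal to $0$ for $|x|\le1/4$ and to $1$ for $|x|\ge1/2$. Let $g(t,x)$ interpolate linearly in time between the values $0$, $\phi(x)$, $1$ at the times $0$, $\epsilon$, $2\epsilon$. Let $g=1$ afterwards.

Both heat potentials of $\partial_tg$ equal $g+O(\epsilon)$, because $g_{xx}$ is bounded and vanishes for $t\geq2\epsilon$. Given $\Lambda\geq1$, choose $\epsilon<1/256$ with $\Lambda\epsilon$ sufficiently small. Cutting off $\partial_tg$ at large $|x|$ makes it square integrable, and changes its potentials on $Q$ arbitrarily little. The Cameron–Martin space lies in the support of a Gaussian measure, so the event

$$\sup_Q|Z^\pm+\Lambda g|\le\omega_0\quad\text{for both signs}$$

has positive probability.

Suppose that a solution exists on $[0,1]$ on this event. Let $T$ be the first time at which $|s|=1$, or $T=1$ if there is none. Constants below do not depend on $\Lambda$.

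*The curve enters $\{g=1\}$.* While $t\le\epsilon$ and $|s|\le1/16$, estimate (2.2) gives $|u|\le2\omega_0$ for $|x|\le1/4$. Lemma 2.1 then gives $|s_t|\le\sqrt t<1/16$. So $|s|<1/16$ on $[0,\epsilon]$.

Put $r_0=1/2$ if $T=1$. Otherwise let $r_0$ be the last time before $T$ at which $|s|=1/2$. In both cases,

$$g(r,s_r)=1\ \text{ on }[r_0,T],\qquad|s_T-s_{r_0}|+\sqrt{T-r_0}\ge\tfrac12. \tag{5.1}$$

*Upper bound.* Let $w=w^\pm$ on the two sides of the curve. It has Gaussian decay in $x$. Put $Y=Z^--Z^+$ and $X=\eta_-Z^--\eta_+Z^+$. Then $Y_t=X_{xx}$, and (1.2) reads

$$\partial_t(w+Y\mathbf 1_{x<s}+\mathbf 1_{x>s})=\partial_x^2\big(\eta(x-s)w+X\mathbf 1_{x<s}\big).$$

Take $\chi$ smooth, equal to $1$ for $x\le-1$ and to $0$ for $x\ge1$. Test the last equation with cutoffs $\varphi_n\to1$, and subtract the equation for $Y$ tested with $\chi\varphi_n$. This gives

$$\int w(T,x)\,dx=s_T-\int Y(T,x)(\mathbf 1_{x<s_T}-\chi)\,dx-\int_0^T\!\!\int X\chi''.$$

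On $Q$ we have $|Y|\le2\omega_0$ and $X=(\eta_+-\eta_-)\Lambda g+O(1)$. Also $\int g\chi''dx=0$ for $t\ge2\epsilon$. Hence $\int w(T,x)\,dx\le C$.

*Lower bound.* Represent $w^\pm(T,x)$ by Brownian motion run backward from $(T,x)$ until it meets the curve, and integrate in $x$. This gives

$$\int w(T,x)\,dx=\sum_\pm\int_0^T-Z^\pm(r,s_r)\,\mu_\pm(dr),$$

where

$$\mu_\pm([r,T])=\mathbb E\max_{r\le r'\le T}\pm\big(s_{r'}-s_T-\sqrt{2\eta_\pm}\,B_{T-r'}\big).$$

The expectation is over an auxiliary Brownian motion $B$. The total masses are bounded, because $|s|\le1$. Taking $r'=r_0$ and using (5.1) gives $(\mu_++\mu_-)([r_0,T])\ge c$.

Since $-Z^\pm\ge\Lambda g-\omega_0$ and $g\geq0$, we obtain $\int w(T,x)\,dx\ge c\Lambda-C$. For large $\Lambda$ this contradicts the upper bound. ∎

## 6. Proof of Theorem 2

Fix $T$, and let $\eta$ now denote either $\eta_+$ or $\eta_-$. Let $p_t$ be the corresponding heat kernel. The Dirichlet kernel on the half-line is

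$$p^0_t(x,y)=p_t(x-y)-p_t(x+y)=p_t(x-y)(1-e^{-xy/\eta t}).$$

It satisfies

$$\frac yx\,p^0_t(x,y)\le Cp_{2t}(x-y),\qquad\int_0^\infty\big(p^0_t(x,y)+y|\partial_yp^0_t(x,y)|\big)dy\le\frac{Cx}{\sqrt t}. \tag{6.1}$$

For the first bound, treat $y\le2x$ and $y>2x$ separately. For the second, use the mean value theorem in $x$ if $x\le\sqrt t$, and bound the two Gaussians separately otherwise.

**Lemma 6.1.** Let $S_t$ be either the heat semigroup on $\mathbb R$, with weight $m=1$, or the Dirichlet semigroup on $(0,\infty)$, with weight $m(y)=y$. Suppose $\sum_k\langle g^k,\varphi\rangle^2\le\|\gamma\varphi\|_1^2+\|\gamma\varphi\|_2^2$. Then $z(t)=\sum_k\int_0^tS_{t-r}g^k\,dW^k_r$ has a continuous version and, for $t\le T$,

$$\mathbb E\sup_{r\le t}\big(\|z(r)/m\|_8^8+\|z(r)/m\|_\infty^8\big)\le C_T\,\mathbb E\int_0^t\|\gamma(r)/m\|_8^8\,dr,$$

provided the right side is finite.

*Proof.* By the factorisation method [6],

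$$z(t)=c\int_0^t(t-r)^{-4/5}S_{t-r}Y(r)\,dr,\qquad Y(r)=\sum_k\int_0^r(r-r')^{-1/5}S_{r-r'}g^k\,dW^k_{r'}.$$

By (6.1), the $L^8$ and $L^\infty$ norms of $S_\theta Y/m$ are at most $C\theta^{-1/16}\|Y/m\|_8$. Since $4/5+1/16<7/8$, Hölder's inequality bounds the supremum by $C\int_0^t\|Y/m\|_8^8$.

The Burkholder inequality and (6.1) give

$$\mathbb E\Big|\frac{Y(r,x)}{m(x)}\Big|^8\le C\,\mathbb E\Big(\int_0^r\theta^{-9/10}\,\big[p_{2\theta}*(\gamma(r-\theta)/m)^2\big](x)\,d\theta\Big)^4.$$

Integrate in $(r,x)$ and apply Young's inequality. ∎

### Step 1: the profiles stay bounded

We treat $v_+$; the argument for $v_-$ is symmetric. Let $U(t,x)=v_+(t,x-s_t)$, extended by zero. Let $V$ solve the heat equation on $\mathbb R$ with the same initial value, drift and noise coefficients, translated by $s$ and extended by zero. Since $s$ is adapted and $C^1$, the change of frame produces no Itô correction.

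If $I=(0,\infty)$, then

$$(\partial_t-\eta_+\partial_x^2)(U-V)=-\eta_+a_+\delta_{s_t}\le0.$$

To see this, multiply a test function by a cutoff vanishing near $y=0$, and use $v_+=a_+y+o(y)$. Hence $0\le U\le V$.

If $I=(0,1)$, then $U-V$ is caloric on $\{U>0\}$ and equals $-V$ elsewhere. Hence $0\le U(t)\le2\sup_{r\le t}\|V(r)\|_\infty$.

Put $J=\|v_+\|_8^8+\|v_+\|_\infty^8$. Let $\sigma_n$ be the minimum of $\tau$ and the first time at which $J\geq n$. Cut off the coefficients at $\sigma_n$. In both cases, Lemma 6.1 and (G) give

$$\mathbb E\sup_{r<t\wedge\sigma_n}J(r)\le C+C\int_0^t\mathbb E\big[J(r)\mathbf 1_{r<\sigma_n}\big]dr.$$

By Gronwall's lemma and monotone convergence, $\sup_{t<\tau\wedge T}\|v_\pm(t)\|_\infty<\infty$ almost surely.

### Step 2: the noise is small compared with a large gradient

Fix $M\geq1$. Let $\sigma$ be the minimum of $\tau$, $T$ and the first time at which $\max_\pm\|v_\pm\|_\infty\ge M$. Let $T_N$ be the first time at which $\max_\pm\|v_\pm\|_*\ge N$. By Step 1 and (S), it suffices to prove

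$$\mathbb P(T_N<\sigma)\to0\qquad(N\to\infty). \tag{6.2}$$

Let $z_\pm$ solve the Dirichlet heat equation on the half-line with zero initial value and coefficients $f_\pm,g_\pm^k$, cut off at $\sigma\wedge T_N$. Before that time,

$$\gamma_\pm/y\le C\min(N,1/y),\qquad\text{so}\qquad\|\gamma_\pm/y\|_8^8\le CN^7.$$

The drift is bounded, so by (6.1) it contributes $O(1)$ to $\|z_\pm\|_*$. Lemma 6.1 therefore gives, for every $\epsilon>0$,

$$\mathbb P\Big(\max_\pm\sup_{t\le T}\|z_\pm(t)\|_*>\epsilon N\Big)\le C\epsilon^{-8}N^{-1}.$$

For fixed $R$, continuity at time $0$ also gives $\mathbb P(T_N\le R/N^2)\to0$. So (6.2) follows once we choose $R$ and $\epsilon$ such that, for large $N$, the event

$$R/N^2<T_N<\sigma,\qquad\max_\pm\sup_{t\le T}\|z_\pm(t)\|_*\le\epsilon N \tag{6.3}$$

is impossible. The rest of the proof is pathwise.

### Step 3: removing the noise

Assume (6.3). Evaluate $v_\pm$ and $z_\pm$ at $(T_N+(t-R)/N^2,\ y/N)$, and rescale $s$ accordingly. We keep the same names. On $[0,R]$ we then have

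$$0\le v_\pm\le M,\qquad \|v_\pm\|_*\le1,\qquad \|z_\pm\|_*\le\epsilon,\qquad \max_\pm\|v_\pm(R)\|_*=1,$$

$$-K(N^{-1}+a_+)\le\dot s\le K(N^{-1}+a_-).$$

In particular $|\dot s|\le2K$. Fix a sign and drop it. Put $\beta=\pm\dot s$ and $\mathcal L=\partial_t-\eta\partial_y^2-\beta\partial_y$.

By (6.1) and Picard iteration, the equation

$$\zeta(t,x)=z(t,x)-\int_0^t\beta(r)\int_0^\infty\partial_yp^0_{t-r}(x,y)\,\zeta(r,y)\,dy\,dr$$

has a continuous solution with $\|\zeta\|_*\le C_R\epsilon$. It satisfies $\mathcal L(v-\zeta)=\nu$.

Let $\bar v$ be the bounded solution of $\mathcal L\bar v=0$ on the rescaled interval, with zero boundary values and $\bar v(0)=v(0)$. Then $0\le\bar v\le M$. For $t>0$ it is $C^1$ in $y$ up to the boundary. Write $\bar a$ for its slope at $0$.

The function $v-\zeta-\bar v$ is a supersolution of $\mathcal L$, and a solution on $\{v>0\}$. It equals $-\zeta$ on the parabolic boundary and is at most $-\zeta$ on $\{v=0\}$.

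Choose $A>0$ with $\eta_\pm A^2-2KA\ge2Ke$. Then $e^{2KAt}(y+1-e^{-Ay})$ is a supersolution, as one checks separately for $y\le1/A$ and $y\ge1/A$. It lies between $y$ and $C_Ry$. Comparison from above and below gives

$$|v-\bar v|\le C_R\,\epsilon\,y.$$

Given $R$, we can therefore choose $\epsilon$ so that, for all large $N$,

$$\|v_\pm-\bar v_\pm\|_*<\tfrac12,\qquad-K\bar a_+-R^{-1/2}\le\dot s\le K\bar a_-+R^{-1/2}. \tag{6.4}$$

### Step 4: the deterministic profiles flatten

We show that $\|\bar v_\pm(R)\|_*\le1/2$ if $R$ is large in terms of $M$, $K$ and $\eta_\pm$ only. With (6.4), this contradicts $\max_\pm\|v_\pm(R)\|_*=1$.

*The interface moves at most diffusively.* Let $r<t$, and let $r_1$ maximise $s$ on $[r,t]$. The function $\bar U(t,x)=\bar v_+(t,x-s_t)$, extended by zero, satisfies

$$(\partial_t-\eta_+\partial_x^2)\bar U\le-\eta_+\bar a_+\delta_{s}.$$

Test this on $[r_1,t]$ with the backward caloric function

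$$\chi(r',x)=\mathbb P\big(x+\sqrt{2\eta_+}B_{t-r'}\le s_{r_1}\big).$$

On the curve, $\chi\ge1/2$. Since $\bar U\ge0$, we get

$$\frac{\eta_+}2\int_{r_1}^t\bar a_+\le M\int_{s_{r_1}}^\infty\chi(r_1,x)\,dx=M\sqrt{\eta_+(t-r_1)/\pi}.$$

By (6.4), $s_r-s_t\le s_{r_1}-s_t\le C_1\sqrt{t-r}$. The other phase gives the opposite inequality. Hence

$$|s_t-s_r|\le C_1\sqrt{t-r}\quad\text{on }[0,R],$$

with $C_1$ independent of $R$.

*The profiles become small near the interface.* Let $R-1\le t\le R$ and $y\le2M$. The Brownian representation of $\bar v_\pm$ gives

$$\bar v_\pm(t,y)\le\vartheta_R:=M\max_\pm\mathbb P\big(2M+\sqrt{2\eta_\pm}B_\theta>-C_1\sqrt\theta\ \text{ for all }\theta\le R-1\big).$$

By the law of the iterated logarithm, $\vartheta_R\to0$ as $R\to\infty$.

*So do their slopes.* Choose $C_2$ large, independently of $R$. Then $C_2(1-e^{-Ay})+R-t$ is a supersolution on $[R-1,R]\times[0,1]$, and it is at least $1$ where $t=R-1$ or $y=1$. Hence

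$$\bar v_\pm(R,y)\le\vartheta_RC_2Ay\qquad(y\le1).$$

For $1\le y\le2M$ we have $\bar v_\pm(R,y)\le\vartheta_R$. For $y\ge2M$ we have $\bar v_\pm\le M\le y/2$. Thus $\|\bar v_\pm(R)\|_*\le1/2$ for large $R$. This proves Theorem 2. ∎

### Proof of Corollary 3

(i) The solution of [8] satisfies (1.3) on $I=(0,1)$. It is constructed up to the explosion time of $\|v_+\|_*+\|v_-\|_*$. For white noise, $\sum_k\langle g^k,\varphi\rangle^2=\|\sigma\varphi\|_2^2$. So (G) holds, and Theorem 2 excludes explosion.

(ii) The solution of [9, 10] is a mild solution in $\mathcal D=H^2\cap H_0^1(\mathbb R_+)$, constructed up to the explosion time of $\|v_+\|_{H^2}+\|v_-\|_{H^2}+|s|$. By [10], $v_\pm\ge0$. The noise has bounded covariance, so $\sum_k\langle g^k,\varphi\rangle^2\le C\|\sigma\varphi\|_1^2$. Thus Theorem 2 applies.

Stop when $|\dot s|+\|v_+\|_\infty+\|v_-\|_\infty$ reaches $n$. The derivative bounds assumed in [10], the chain rule, and the inequality $\|v'\|_4^2\le3\|v\|_\infty\|v''\|_2$ give

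$$\|\mu(\cdot,v)\pm\dot s\,v'\|_{H^1}+\|\sigma(\cdot,v)\|_{H^2}\le C_n(1+\|v\|_{H^2}).$$

By [10, Appendix B], the Hilbert–Schmidt norm of the noise coefficient in $\mathcal D$ is at most $C\|\sigma(\cdot,v)\|_{H^2}$. The Dirichlet semigroup maps $H^1$ to $\mathcal D$ with norm $O(t^{-7/8})$ for $t\le T$.

The maximal inequality for stochastic convolutions and the singular Gronwall lemma now bound $\mathbb E\sup\|v_\pm\|_{H^2}^4$ on $[0,T]$ before the stopping time. By Theorem 2, almost surely the stopping does not occur before $\tau\wedge T$ once $n$ is large. Hence there is no explosion. ∎
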